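\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\def\AA{\mathbb{A}}
\def\BB{\mathbb{B}}
\def\CC{\mathbb{C}}
\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\VV{\mathbb{V}}
\def\WW{\mathbb{W}}
\def\ZZ{\mathbb{Z}}
\def\calF{\mathcal{F}}
\def\calG{\mathcal{G}}
\def\calH{\mathcal{H}}
\def\calI{\mathcal{I}}
\def\calL{\mathcal{L}}
\def\calR{\mathcal{R}}
\def\calS{\mathcal{S}}
\def\frX{\mathfrak{X}}
\def\rmH{\mathrm{H}}
\def\rmP{\mathrm{P}}
\def\rmU{\mathrm{U}}
\def\Sp{\mathrm{Sp}}
\def\Gal{\mathrm{Gal}}
\def\Aut{\mathrm{Aut}}
\def\Hom{\mathrm{Hom}}
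\def\Lie{\mathrm{Lie}}

\begin{document}
\title[Galois conjugation of quaternionic hyperbolic manifolds]{Galois conjugation on the torsion cohomology of quaternionic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we construct a Galois action on the cohomology, in degrees less than $n$, of the twistor space of a congruence quaternionic hyperbolic manifold of real dimension $4n$. This complex manifold is not algebraic. We deduce a Hecke equivariant Jacquet--Langlands correspondence for torsion classes, in the same degrees and at every prime, between forms of $\Sp(n,1)$ which are non-compact at different real places. Both results rest on a Lefschetz theorem: the ball quotients lying in the twistor space, glued along their inclusions, recover its homotopy type below degree $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

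\subsection{Motivations}
This article compares the torsion in the cohomology of arithmetic manifolds whose groups agree at every finite place and differ at infinity. We begin with the case of ball quotients, where such a comparison is classical. Let $F$ be a totally real field and let $K$ be a CM quadratic extension of $F$. Let $W$ and $W'$ be hermitian spaces over $K$ which are isometric at all finite places. Suppose that they have signature $(n,1)$ at real places $\tau$ and $\tau'$ respectively, and are positive definite at the remaining real places. The following is a special case of the theory of conjugation of Shimura varieties, see \cite{La}, \cite{Ka} and \cite{MS}.

\begin{thm}[Conjugation of ball quotients]
The towers of ball quotients attached to $\rmU(W)$ and $\rmU(W')$ are conjugate under an automorphism of $\CC$. In particular their cohomology groups with finite coefficients are isomorphic as Hecke modules.
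\end{thm}

The second assertion is a Jacquet--Langlands correspondence for torsion classes. Such correspondences are expected between inner forms quite generally, and they have been studied in depth by Calegari and Venkatesh \cite{CV}. A torsion class need not come from an automorphic form, and the proof above depends entirely on the fact that ball quotients are algebraic varieties.

Now replace $\rmU(n,1)$ by $\Sp(n,1)$. The symmetric space has no invariant complex structure. The usual substitute is the flag domain
\begin{equation*}
D=\Sp(n,1)/(\rmU(1)\times\Sp(n)),
\end{equation*}
whose arithmetic quotients are among the complex manifolds introduced by Griffiths and Schmid \cite{GS}. They are the twistor spaces of quaternionic hyperbolic manifolds. The obstacle to conjugating them is the following case of the main theorem of \cite{GRT}.

\begin{thm}[Griffiths--Robles--Toledo]
The quotient of $D$ by a lattice in $\Sp(n,1)$ is not an algebraic variety.
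\end{thm}

This leaves two problems. Does a Galois group nevertheless act on the cohomology of these manifolds? Does the Jacquet--Langlands correspondence between two real places still hold for torsion classes? We answer both affirmatively in degrees less than $n$. The reason is that the twistor space contains a great many ball quotients, and the way in which they lie inside one another is algebraic.

\subsection{Main results}
Let $B$ be a totally definite quaternion algebra over $F$ and let $n\geq 2$. For a real place $\tau$ of $F$, let $V_\tau$ be the hermitian space of dimension $n+1$ over $B$ which has signature $(n,1)$ at $\tau$ and is positive definite at the other real places. Put $G_\tau=\rmU(V_\tau)$. The groups $G_\tau(\AA_f)$ are all identified with a single group $\GG$, see \S\ref{twistor}. For a small open compact subgroup $U$ of $\GG$ we have the manifold
\begin{equation*}
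M_{\tau,U}=G_\tau(F)\backslash X_\tau\times\GG/U,
\end{equation*}
where $X_\tau$ is quaternionic hyperbolic space of real dimension $4n$. It is compact when $F\neq\QQ$. A finite abelian group $N$ with a continuous action of $U$ defines a local system on $M_{\tau,U}$, again denoted by $N$. We call a system of maps between cohomology groups, indexed by the pairs $(U,N)$, \emph{Hecke equivariant} if it is functorial in $N$ and commutes with right translation by $\GG$ and with restriction and transfer for open subgroups of $U$. Such maps commute with all Hecke operators, including those at the primes of the level.

\begin{Thm}\label{JL}
Let $\tau$ and $\tau'$ be real places of $F$. For $i<n$ and for $i>3n$ there are Hecke equivariant isomorphisms
\begin{equation*}
\rmH^i(M_{\tau,U},N)\cong \rmH^i(M_{\tau',U},N).
\end{equation*}
\end{Thm}

No localization at a maximal ideal of the Hecke algebra is made, and no prime is excluded from the order of $N$.

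\begin{corollary*}
For $i<n$, the modules $\rmH_i(M_{\tau,U},\ZZ)\otimes\widehat{\ZZ}$ and $\rmH_i(M_{\tau',U},\ZZ)\otimes\widehat{\ZZ}$ over the Hecke ring $\ZZ[U\backslash\GG/U]$ are isomorphic. In particular the two integral homology groups are isomorphic as abelian groups, and the Hecke ring acts on them through the same quotient.
\end{corollary*}

Next we state our result on the Galois action. Choose a quadratic subfield $K$ of $B$. It is a CM field, and we let $E$ be its normal closure in $\CC$. An embedding $\psi:K\rightarrow\CC$ above $\tau$ defines the twistor space $T_{\psi,U}$, a complex manifold which is a $\PP^1(\CC)$-bundle over $M_{\tau,U}$. Let $\zeta\in\rmH^2(T_{\psi,U},\ZZ)$ be its tautological class. Its square comes from a class $\kappa\in\rmH^4(M_{\tau,U},\ZZ)$, and we define the primitive cohomology by
\begin{equation*}
\rmP^i(M_{\tau,U},N)=\frac{\rmH^i(M_{\tau,U},N)}{\kappa\,\rmH^{i-4}(M_{\tau,U},N)}=\frac{\rmH^i(T_{\psi,U},N)}{\zeta\,\rmH^{i-2}(T_{\psi,U},N)}.
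\end{equation*}

\begin{Thm}\label{Galois}
Fix a CM type of $K$ containing $\psi$. For $i<n$ there is a continuous Hecke equivariant action of $\Gal(\overline{\QQ}/E)$ on $\rmH^i(T_{\psi,U},N)$ with the following properties.
\begin{enumerate}
\item The restriction to the ball quotients of \S\ref{balls} is equivariant for the Galois action given by their moduli interpretation.
\item We have $\sigma(\zeta x)=\chi(\sigma)^{-1}\zeta\,\sigma(x)$ for $x$ of degree $i-2$, where $\chi$ is the cyclotomic character.
\item The induced action on $\rmP^i(M_{\tau,U},N)$ factors through $\Gal(\QQ^{\mathrm{cm}}/E)$, where $\QQ^{\mathrm{cm}}$ is the compositum of all CM fields.
\end{enumerate}
\end{Thm}

Both theorems are deduced from the following algebraic model.

\begin{Thm}\label{model}
There is a semi-simplicial scheme $Z_{\psi,U}$ over $\CC$, whose terms are disjoint unions of ball quotients, together with a map
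\begin{equation*}
|Z_{\psi,U}(\CC)|\longrightarrow T_{\psi,U}
\end{equation*}
from its geometric realization, such that the following hold.
\begin{enumerate}
\item The map is holomorphic on each term and is $n$-connected.
\item For every $\sigma\in\Aut(\CC)$ there is an isomorphism $\sigma Z_{\psi,U}\cong Z_{\sigma\psi,U}$.
\end{enumerate}
These maps are compatible with change of $U$ and with right translation by $\GG$.
\end{Thm}

We should say what is not proved. The correspondence remains open in the degrees $n\leq i\leq 3n$, which include the middle degree. We also do not relate the Frobenius eigenvalues in Theorem \ref{Galois} to Satake parameters.

The main step is Theorem \ref{model}(1). Viewed over $K$, the space $V_\tau$ is symplectic, the domain $D$ is open in the complex projective space of $V_\tau$, and the balls we use are the traces on $D$ of the isotropic subspaces defined over $K$. We prove in Theorem \ref{Lefschetz} that these subspaces recover the homotopy type of \emph{every} open subset of the projective space below degree $n$. This statement is local, which makes an induction on $n$ possible.

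\subsection{Survey of related results}
We list the earlier work closest to our results and methods.
\begin{itemize}
\item Milne and Suh \cite{MS} and Stover \cite{St} used conjugation of Shimura varieties to compare non-isomorphic lattices. For $\Sp(n,1)$, Kammeyer and Kionke \cite{KK} point out that an analogous comparison of fundamental groups would follow from the congruence subgroup property. We make no assumption about this property.
\item Calegari and Venkatesh \cite{CV} compare the orders of torsion homology groups of arithmetic hyperbolic $3$-manifolds by means of analytic torsion. Treumann and Venkatesh \cite{TV} transfer mod $p$ eigenclasses by Smith theory when there is an automorphism of order $p$. Scholze \cite{Sc} reaches certain non-hermitian manifolds through the boundary of a Shimura variety.
\item Carayol \cite{Ca} and Green, Griffiths and Kerr \cite{GGK} have pursued arithmetic structures on Griffiths--Schmid manifolds. Their work concerns coherent cohomology, which we do not treat. Feng, Galatius and Venkatesh \cite{FGV} compute a Galois action in a stable range from CM points, in a setting where the ambient space is algebraic.
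\item The connectivity of subcomplexes of symplectic buildings defined by a hermitian form is the subject of Phan theory, see \cite{GHS} and \cite{KW}. There the condition imposed is non-degeneracy, while ours is an open condition in the complex topology. Theorem \ref{Lefschetz} may also be seen as a rational analogue of the flexibility of horizontal maps into contact manifolds, due to Gromov \cite{Gr}.
\item The use of an auxiliary CM abelian variety in the moduli problem is taken from Kudla and Rapoport \cite{KR} and from Rapoport, Smithling and Zhang \cite{RSZ}.
\end{itemize}

\subsection{Notations and conventions}
We write $\AA_f$ for the finite ad\`eles of $F$ and $c$ for complex conjugation on $\CC$. Hermitian spaces are right modules, and their forms are non-degenerate and linear in the second variable. An open compact subgroup of $\GG$ is \emph{small} if its projection to the factor at some finite place is torsion free.

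For $k\geq -1$, a space is $k$-connected if it is non-empty and its homotopy groups vanish in degrees at most $k$. Every space is $k$-connected for $k\leq -2$. The join of an $a$-connected complex and a $b$-connected complex is $(a+b+2)$-connected. A map is $k$-connected if its homotopy fibres are $(k-1)$-connected. It then induces isomorphisms on cohomology with local coefficients in degrees less than $k$, and every map from a sphere of dimension at most $k$ to the target lifts up to homotopy. A poset is identified with its order complex. Two order preserving maps $f$ and $g$ with $f\leq g$ are homotopic.

\section{Review of connectivity criteria}

\subsection{Posets}
We use the following form of Quillen's fibre theorem \cite[\S9]{Qu}.

\begin{lemma}\label{fibre}
Let $f:P\rightarrow Q$ be a map of posets, where the chains in $Q$ have bounded length. Suppose that the join $f^{-1}(Q_{\leq q})*Q_{>q}$ is $(k-1)$-connected for every $q\in Q$. Then $f$ is $k$-connected. The same conclusion holds if every $f^{-1}(Q_{\geq q})*Q_{<q}$ is $(k-1)$-connected.
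\end{lemma}

\begin{proof}
Order $P\sqcup Q$ by adding the relations $p<q$ for $f(p)\leq q$. This poset deformation retracts onto $Q$. Build it from $P$ by adding the elements of $Q$ in decreasing order of height. Adding $q$ attaches a cone on $f^{-1}(Q_{\leq q})*Q_{>q}$, and this is a $k$-connected inclusion. The second statement follows by reversing the orders.
\end{proof}

We also recall the Solomon--Tits theorem \cite[Theorem 4.73]{AB}: the poset of non-zero isotropic subspaces of a symplectic space of dimension $2r$ is $(r-2)$-connected.

\subsection{A local criterion}
The next lemma is a Vietoris theorem in the style of Smale \cite{Sm} and Kozlowski \cite{Ko}.

\begin{lemma}\label{local}
Let $f:Z\rightarrow Y$ be a continuous map with dense image to a smooth manifold, and let $k\geq0$. Suppose that every neighbourhood $O_1$ of every point $y\in Y$ contains a neighbourhood $O_2$ of $y$ such that each map $S^i\rightarrow f^{-1}(O_2)$ with $0\leq i<k$ is null-homotopic in $f^{-1}(O_1)$. Then $f$ is $k$-connected.
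\end{lemma}

\begin{proof}
Let $\Delta$ be a disc of dimension $i\leq k$, and let $a:\Delta\rightarrow Y$ and $b:\partial\Delta\rightarrow Z$ satisfy $fb=a|_{\partial\Delta}$. We must extend $b$ to $\Delta$ so that $fb$ is homotopic to $a$ relative to $\partial\Delta$.

Fix a Riemannian metric on $Y$. As $a(\Delta)$ is compact, for each $\varepsilon>0$ there is $\rho(\varepsilon)\in(0,\varepsilon)$ with the following property. For every $y\in a(\Delta)$, a sphere in $Z$ of dimension less than $k$ lying over the ball of radius $\rho(\varepsilon)$ about $y$ bounds a disc lying over the ball of radius $\varepsilon$. Choose $\varepsilon_i$ small, and put $\varepsilon_{r-1}=\rho(\varepsilon_r)/2$ for $1\leq r\leq i$.

Triangulate $\Delta$ so that the image under $a$ of each simplex $s$ has diameter less than $\varepsilon_0$, and choose a vertex $v_s$ of $s$. We extend $b$ over the $r$-simplices $s$ by induction on $r$, in such a way that $fb(s)$ lies within $\varepsilon_r$ of $a(v_s)$. This already holds for the simplices of $\partial\Delta$. For $r=0$ we use the density of the image. For $r>0$, the set $fb(\partial s)$ lies within $\varepsilon_{r-1}+\varepsilon_0\leq\rho(\varepsilon_r)$ of $a(v_s)$, so the extension exists. In the end $fb$ is $2\varepsilon_i$-close to $a$, and short geodesics give the homotopy.
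\end{proof}

\section{A Lefschetz theorem for rational isotropic subspaces}

\subsection{Families of subspaces}
In this section $K$ is any dense subfield of $\CC$ and $V$ is a finite dimensional $K$-vector space. Subspaces of $V$ are $K$-subspaces. We write $\PP(W)$ for the complex projective space of lines in $W_\CC=W\otimes_K\CC$. We say that $W$ \emph{meets} a subset $O$ of $\PP(V)$ if $\PP(W)\cap O$ is non-empty.

A \emph{family} is a set $\calF$ of non-zero subspaces of $V$ which contains every non-zero subspace of each of its members. For an open set $O\subset\PP(V)$, let $\calF(O)$ be the poset of members of $\calF$ which meet $O$. Let $\frX_\calF(O)$ be the geometric realization of the semi-simplicial space
\begin{equation}\label{hocolim}
[k]\longmapsto\bigsqcup_{W_0\subsetneq\dots\subsetneq W_k}\PP(W_0)\cap O,
\end{equation}
where the $W_r$ lie in $\calF$ and each face map omits one of them. There is a natural map $\frX_\calF(O)\rightarrow O$. The inverse image of an open subset $O'$ is $\frX_\calF(O')$.

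A \emph{chart} is the complement in $\PP(V)$ of a hyperplane defined over $K$. A \emph{convex set} will mean a non-empty convex open subset of a chart. If $O$ is convex, then every $\PP(W)\cap O$ is empty or contractible, and therefore
\begin{equation}\label{convex}
\frX_\calF(O)\longrightarrow\calF(O)
\end{equation}
is a weak equivalence. So the hypothesis of Lemma \ref{local} can be checked on the posets attached to convex neighbourhoods.

\subsection{Families of hyperplanes}

\begin{lemma}\label{grid}
Let $\dim V=d+1$ and let $\lambda_1,\dots,\lambda_d$ be affine coordinates, defined over $K$, on a chart. Let $\calH$ be a set of hyperplanes of $V$ which contains the hyperplanes $\{\lambda_r=t\}$ for all $r$ and all $t\in K$. Let $\calF$ be the family of non-zero subspaces of members of $\calH$. Then $\calF(O)$ is $(d-2)$-connected for every convex subset $O$ of the chart.
\end{lemma}

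\begin{proof}
This is clear for $d\leq1$, and we argue by induction on $d$. Suppose first that $O=O^{(1)}\times\dots\times O^{(d)}$ is a product of discs. The poset $\calF(O)$ is covered by the subposets of subspaces of the various $H\in\calH$, and each non-empty intersection of these has a largest element. If $\calH$ consists only of the hyperplanes $\{\lambda_r=t\}$, the nerve of this covering is the join of the $d$ non-empty discrete sets $K\cap O^{(r)}$. So $\calF(O)$ is $(d-2)$-connected in this case.

Now add to $\calH$ one more hyperplane $H$ which meets $O$. This attaches a cone on $\calF_H(O\cap\PP(H))$, where $\calF_H$ is the family in $H$ defined by the intersections of $H$ with the earlier hyperplanes. Some $d-1$ of the $\lambda_r$ restrict to coordinates on $H$, so this poset is $(d-3)$-connected by induction. Thus $\calF(O)$ remains $(d-2)$-connected. A sphere involves only finitely many members of $\calH$, and so the lemma holds for products of discs.

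By \eqref{convex} and Lemma \ref{local}, the map $\frX_\calF(O)\rightarrow O$ is now $(d-1)$-connected for every open subset $O$ of the chart. When $O$ is convex this is the assertion.
\end{proof}

\subsection{Isotropic subspaces}

\begin{theorem}\label{Lefschetz}
Let $\omega$ be an alternating form on $V$ of rank $2m+2$, where $m\geq0$. Let $\calI$ be the family of non-zero isotropic subspaces. Then $\frX_\calI(O)\rightarrow O$ is $m$-connected for every open set $O\subset\PP(V)$. In particular $\calI(O)$ is $(m-1)$-connected if $O$ is convex.
\end{theorem}

\begin{proof}
Every line is isotropic, so the map has dense image. This settles the case $m=0$. Let $m\geq1$ and assume the theorem for all smaller values of $m$. We verify the hypothesis of Lemma \ref{local} with $k=m$. In the first three steps $\omega$ is assumed to be non-degenerate.

\medskip
\noindent\emph{Step 1. The choice of neighbourhood.}
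Let $o\in O$ and let $O_1\subset O$ be a convex neighbourhood of $o$. We identify its chart with $\{x\in V_\CC:\omega(u_0,x)=1\}$ for some $u_0\in V$. The projective hyperplane $o^\perp$ contains $o$ and has positive dimension. So we may choose $p_0\in O_1$ with $p_0\neq o$ and $\omega(o,p_0)=0$. Complete $u_0$ to a basis $u_0,\dots,u_{2m+1}$ of $V$ such that the affine coordinates $\lambda_r=\omega(u_r,\cdot)$ satisfy $\lambda_r(p_0)\neq\lambda_r(o)$ for all $r\geq1$.

For $x$ near $o$ and $p$ near $p_0$, put
\begin{equation*}
y_r(x,p)=x-\frac{\omega(x,p)}{\lambda_r(p)-\lambda_r(x)}\,\bigl(u_r-\lambda_r(x)u_0\bigr)\in V_\CC.
\end{equation*}
Then $\omega(y_r(x,p),p)=0$ and $y_r(o,p_0)=o$. By continuity there are a convex neighbourhood $O_2\subset O_1$ of $o$ and a $K$-rational point $p\in O_1$ such that, for all $r\geq 1$ and all $x\in O_2$, the vector $y_r(x,p)$ is defined and spans a line belonging to $O_1$. We fix these choices.

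Call $W\in\calI(O_2)$ \emph{good} if it lies in a hyperplane $\{\lambda_r=t\}=(u_r-tu_0)^\perp$ with $r\geq1$ and $t\in K$. Let $\calG\subset\calI(O_2)$ be the poset of good subspaces. We have
\begin{equation}\label{meets}
(W+Kp)^\perp\text{ meets }O_1\text{ for every }W\in\calG.
\end{equation}
Indeed, take $x\in\PP(W)\cap O_2$. Then $\lambda_r(x)=t$, and both $x$ and $u_r-tu_0$ are orthogonal to $W$. Hence $y_r(x,p)$ is orthogonal to $W$ as well as to $p$.

\medskip
\noindent\emph{Step 2. The inclusion $\calG\rightarrow\calI(O_2)$ is $(m-1)$-connected.}
Let $W\in\calI(O_2)$ have dimension $d+1$. If $W$ is good, the poset of good subspaces of $W$ is a cone. If it is not, the hyperplanes $\{\lambda_r=t\}$ cut out hyperplanes of $W$, and some $d$ of the $\lambda_r$ restrict to coordinates on $W$. In both cases the poset of good subspaces of $W$ is $(d-2)$-connected, by Lemma \ref{grid} in the second case.

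On the other hand, $\calI(O_2)_{>W}$ is the poset of non-zero isotropic subspaces of $W^\perp/W$. This space has dimension $2(m-d)$, so the poset is $(m-d-2)$-connected. The join of the two posets is $(m-2)$-connected, and Lemma \ref{fibre} applies.

\medskip
\noindent\emph{Step 3. Contracting spheres.}
Consider the posets
\begin{equation*}
\calS=\{Y\in\calI(O_1):Y\subset p^\perp\},\qquad
\calR=\{(W,Y)\in\calG\times\calS:\omega(W,Y)=0\}.
\end{equation*}
The relations $Y\subset Y+Kp\supset Kp$ contract $\calS$. The relations $W\subset W+Y\supset Y$ show that the two projections from $\calR$ to $\calI(O_1)$ are homotopic. So if $\pi:\calR\rightarrow\calG$ is the first projection, the composite
\begin{equation}\label{null}
\calR\xrightarrow{\ \pi\ }\calG\longrightarrow\calI(O_2)\longrightarrow\calI(O_1)
\end{equation}
is null-homotopic.

We claim that $\pi$ is $(m-1)$-connected. Let $W\in\calG$ have dimension $d+1$. The map $(W',Y)\mapsto(W,Y)$ deformation retracts $\pi^{-1}(\calG_{\geq W})$ onto the poset $\calS_W$ of isotropic subspaces of $(W+Kp)^\perp$ which meet $O_1$. If $p\in W^\perp$, then $\calS_W$ is contractible for the same reason as $\calS$. Otherwise $(W+Kp)^\perp$ has dimension $2m-d$, and its radical $W\cap p^\perp$ has dimension $d$. Thus $\omega$ has rank $2(m-d)$ on it. By \eqref{meets}, its projective space meets $O_1$ in a convex set. The induction hypothesis shows that $\calS_W$ is $(m-d-2)$-connected if $d<m$, and for $d=m$ this assertion is vacuous.

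The poset $\calG_{<W}$ consists of all proper subspaces of $W$ which meet $O_2$. It is $(d-2)$-connected by Lemma \ref{grid}. So $\calS_W*\calG_{<W}$ is $(m-2)$-connected, and the claim follows from Lemma \ref{fibre}.

By the claim and Step 2, each map $S^i\rightarrow\calI(O_2)$ with $i\leq m-1$ lifts to $\calR$ up to homotopy. By \eqref{null} it is null-homotopic in $\calI(O_1)$. This proves the theorem when $\omega$ is non-degenerate.

\medskip
\noindent\emph{Step 4. The degenerate case.}
Let $R$ be the radical of $\omega$. It is enough to show that each point $o$ has arbitrarily small convex neighbourhoods $O_2$ for which $\calI(O_2)$ is $(m-1)$-connected. If $o\in\PP(R)$, the relations $W\subset W+R\supset R$ contract $\calI(O_2)$.

Otherwise, write $V=\overline{V}\oplus R$ and choose a chart containing $o$ whose hyperplane at infinity contains $R$. This chart is the product of a chart of $\PP(\overline{V})$ with $R_\CC$. Take for $O_2$ a product $\overline{O}\times O_R$ of convex sets. The map $W\mapsto(W+R)/R$ is a homotopy equivalence from $\calI(O_2)$ to the poset of isotropic subspaces of $\overline{V}$ which meet $\overline{O}$, with inverse $\overline{W}\mapsto\overline{W}\oplus R$. The latter poset is $(m-1)$-connected by the non-degenerate case.
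\end{proof}

\section{The algebraic model of the twistor space}

\subsection{The twistor space}\label{twistor}
We return to the notation of the introduction. A hermitian space over $B$ is determined by its dimension and its signatures, and at a finite place it is determined by its dimension alone \cite[Chapter 10]{Sch}. Let $\VV=(B\otimes_F\AA_f)^{n+1}$ with its standard form, and put $\GG=\rmU(\VV)$. For each $\tau$ we fix an isometry $V_\tau\otimes_F\AA_f\cong\VV$. Let $U\subset\GG$ be small. Then all the groups $G_\tau(F)\cap gUg^{-1}$ are torsion free.

Write $B=K\oplus jK$, where $ja=\overline{a}j$ for $a\in K$ and $j^2=-\beta$ with $\beta\in F$ totally positive. We decompose the form $h$ of $V_\tau$ as
\begin{equation*}
h(x,y)=h_1(x,y)+j\,\omega(x,y),\qquad h_1(x,y),\ \omega(x,y)\in K.
\end{equation*}
The form $h_1$ is hermitian over $K$. The form $\omega$ is $K$-bilinear and alternating. It is non-degenerate, because $\omega(x,yj)=\overline{h_1(x,y)}$. Thus $V_\tau$ is a symplectic space of dimension $2n+2$ over $K$.

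Let $\psi:K\rightarrow\CC$ lie above $\tau$. Then $V_\tau\otimes_{K,\psi}\CC=V_\tau\otimes_{F,\tau}\RR$. Let $X_\tau$ be the set of negative quaternionic lines in this space, and let $D_\psi\subset\PP(V_\tau)$ be the open set of negative complex lines. We define
\begin{equation*}
T_{\psi,U}=G_\tau(F)\backslash D_\psi\times\GG/U.
\end{equation*}
The underlying real manifold is the same for $\psi$ and $\overline{\psi}$. It carries the \emph{antipodal map} $\iota:\ell\mapsto\ell j$, which covers the identity of $M_{\tau,U}$.

The space $T_{\psi,U}$ is the projectivization of the tautological quaternionic line bundle on $M_{\tau,U}$, regarded as a complex bundle of rank two. The first Chern class of this bundle is zero. Put $\zeta=c_1(\mathcal{O}(1))$. Then $\iota^*\zeta=-\zeta$, the class $\zeta^2$ comes from a class $\kappa$ on $M_{\tau,U}$, and the Leray--Hirsch theorem gives a Hecke equivariant decomposition
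\begin{equation}\label{LH}
\rmH^i(T_{\psi,U},N)=\rmH^i(M_{\tau,U},N)\oplus\zeta\,\rmH^{i-2}(M_{\tau,U},N).
\end{equation}
These groups are finite, since arithmetic manifolds have the homotopy type of finite complexes.

\subsection{Ball quotients in the twistor space}\label{balls}
Let $W\subset V_\tau$ be an isotropic $K$-subspace which meets $D_\psi$. On $W$ we have $h=h_1$. By density $W$ contains a vector $e$ which is negative at $\tau$, and the orthogonal complement of $eB$ is totally positive definite. It follows that $W$ is a hermitian space over $K$ with exactly one negative direction at $\tau$ and none at the other real places. Moreover $W\otimes_KB$ embeds isometrically in $V_\tau$, with totally positive definite complement. In particular $\BB(W)=\PP(W)\cap D_\psi$ is a complex ball, possibly a point.

Let $Z_{\psi,U}(\CC)$ be the semi-simplicial complex manifold whose term of degree $k$ is
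\begin{equation}\label{Zk}
G_\tau(F)\Big\backslash\Bigl(\bigsqcup_{W_0\subsetneq\dots\subsetneq W_k}\BB(W_0)\Bigr)\times\GG/U,
\end{equation}
where the $W_r$ run through $\calI(D_\psi)$. This term is empty for $k>n$. The stabilizer in $G_\tau$ of a flag is the product of $\rmU(W_0)$ with totally definite unitary groups. Hence each component of \eqref{Zk} is the quotient of a ball by an arithmetic group acting freely.

\begin{proposition}\label{connected}
The natural map $|Z_{\psi,U}(\CC)|\rightarrow T_{\psi,U}$ is $n$-connected.
\end{proposition}

\begin{proof}
Its pull-back along the covering $D_\psi\times\GG/U\rightarrow T_{\psi,U}$ is the map
\begin{equation*}
\frX_\calI(D_\psi)\times\GG/U\longrightarrow D_\psi\times\GG/U.
\end{equation*}
This is $n$-connected by Theorem \ref{Lefschetz}.
\end{proof}

\subsection{The moduli interpretation}
Choose a CM type $\Psi$ of $K$ containing $\psi$. Abelian varieties will be taken up to isogeny, with an action of $K$ and a polarization whose Rosati involution induces complex conjugation on $K$. Fix one such abelian variety $(A_0,\lambda_0)$ of dimension $[F:\QQ]$ and CM type $\Psi$, and put $\delta=(A_0,\lambda_0,\psi)$.

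For another one $(A,\lambda)$, let $\WW(A)$ be the module of $K\otimes_F\AA_f$-linear maps from the rational adelic Tate module of $A_0$ to that of $A$. It carries the hermitian form
\begin{equation*}
(x,y)\longmapsto\lambda_0^{-1}x^\vee\lambda y\in K\otimes_F\AA_f.
\end{equation*}
Let $Z_{\delta,U,k}$ be the moduli space of the tuples $(A,\lambda;L_1,\dots,L_k;V';\overline{\eta})$ of the following kind.
\begin{itemize}
\item The $\overline{\psi}$-eigenspace of $\Lie(A)$ has dimension one, and the $\overline{\varphi}$-eigenspace is zero for every other $\varphi\in\Psi$.
\item The $L_r$ are non-zero totally positive definite hermitian spaces over $K$.
\item $V'$ is a totally positive definite hermitian space over $B$, possibly zero.
\item $\overline{\eta}$ is a $U$-orbit of isometries
\begin{equation*}
\eta:\VV\xrightarrow{\ \sim\ }\bigl(\WW(A)\otimes_KB\bigr)\oplus\Bigl(\bigoplus_{r=1}^kL_r\otimes_KB\oplus V'\Bigr)\otimes_F\AA_f.
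\end{equation*}
\end{itemize}
An isomorphism of tuples consists of a $K$-linear quasi-isogeny preserving $\lambda$ and of isometries of the $L_r$ and of $V'$, which together preserve $\overline{\eta}$.

The face map $d_0$ replaces $A$ by $A\times(L_1\otimes_KA_0)$, with the product polarization, and deletes $L_1$. For $0<r<k$, the face map $d_r$ replaces the pair $L_r,L_{r+1}$ by $L_r\oplus L_{r+1}$. The face map $d_k$ replaces $V'$ by $(L_k\otimes_KB)\oplus V'$ and deletes $L_k$. None of them changes $\overline{\eta}$ or the line $\calL=\Lie(A)_{\overline{\psi}}$.

\begin{proposition}\label{moduli}
The spaces $Z_{\delta,U,k}$ form a semi-simplicial scheme $Z_{\delta,U}$. Its terms are disjoint unions of smooth quasi-projective varieties over any number field $E_0\supset E$ over which $(A_0,\lambda_0)$ and its $K$-action are defined. Its complex points are identified with $Z_{\psi,U}(\CC)$, compatibly with $U$ and $\GG$. The first Chern class of the line bundle $\calL$ is the pull-back of $\zeta$.
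\end{proposition}

\begin{proof}
For a tuple over $\CC$, put $W_0=\Hom_K(\rmH_1(A_0,\QQ),\rmH_1(A,\QQ))$. This is a hermitian space over $K$ with $W_0\otimes_F\AA_f=\WW(A)$, and
\begin{equation*}
\rmH_1(A,\RR)=W_0\otimes_K\rmH_1(A_0,\RR).
\end{equation*}
By the condition on $\Lie(A)$, the complex structure of $A$ is opposite to that of $A_0$ on the summand given by one line $\ell\subset W_0\otimes_{K,\psi}\CC$, and agrees with it on the orthogonal complement. By the Riemann relations, $\ell$ is negative and its complement in $W_0\otimes_\QQ\RR$ is positive definite. Conversely every such pair $(W_0,\ell)$ defines $(A,\lambda)$.

The space $(W_0\oplus L_1\oplus\dots\oplus L_k)\otimes_KB\oplus V'$ has the same dimension and signatures as $V_\tau$. Choose an isometry between the two. The subspaces $W_r=W_0\oplus L_1\oplus\dots\oplus L_r$ then form a flag in $\calI(D_\psi)$, the line $\ell$ is a point of $\BB(W_0)$, and $\overline{\eta}$ is an element of $\GG/U$. The isometry is unique up to $G_\tau(F)$, and every flag arises in this way by \S\ref{balls}. So the isomorphism classes of tuples are the points of \eqref{Zk}, and the face maps agree. The tuples have no non-trivial automorphisms, because $G_\tau(F)$ acts freely.

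To see the algebraic structure, fix the spaces $L_r$ and $V'$ and the isometry class $\WW$ of $\WW(A)$. Fix also an isometry of the target of $\eta$ with $\VV$. Let $S_\infty$ be the tower of moduli spaces of pairs $(A,\lambda)$ with an isometry $\WW\cong\WW(A)$, as in \cite{KR} and \cite{RSZ}. The corresponding part of $Z_{\delta,U,k}$ is the quotient of $S_\infty\times\GG/U$ by
\begin{equation*}
\rmU(\WW)\times\prod_r\rmU(L_r)(F)\times\rmU(V')(F).
\end{equation*}
The last factors are discrete in their adelic groups, since they are totally definite. So the stabilizer of a point of $\GG/U$ contains an open compact subgroup of $\rmU(\WW)$ with finite index. The quotient is therefore a disjoint union of quotients of moduli spaces of finite level by finite groups acting freely.

Finally, $\calL$ is the complex conjugate of $\ell\otimes\Lie(A_0)_\psi$. The second factor is a constant line, and the hermitian form identifies the conjugate of $\ell$ with its dual. So $\calL$ is topologically the pull-back of $\mathcal{O}(1)$.
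\end{proof}

\subsection{Conjugation}
Let $\sigma\in\Aut(\CC)$ and put $\sigma\delta=(\sigma A_0,\sigma\lambda_0,\sigma\psi)$. Since $K$ is a CM field, we have $\sigma\overline{\varphi}=\overline{\sigma\varphi}$ for every embedding $\varphi$. Hence $\sigma A$ satisfies the condition on the Lie algebra for $\sigma\delta$ whenever $A$ satisfies it for $\delta$. The action of $\sigma$ on torsion points gives an isomorphism $\WW(A)\cong\WW(\sigma A)$. It is an isometry, because the Weil pairings of $A$ and of $A_0$ are twisted by the same unit $\chi(\sigma)$. Conjugating $(A,\lambda)$, transporting $\overline{\eta}$, and keeping the $L_r$ and $V'$, we obtain an isomorphism of semi-simplicial schemes
\begin{equation}\label{conj}
\sigma Z_{\delta,U}\xrightarrow{\ \sim\ }Z_{\sigma\delta,U}.
\end{equation}
It respects $\calL$, change of level and right translation by $\GG$, and it is transitive in $\sigma$.

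\begin{proof}[Proof of Theorem \ref{model}]
By Borel's theorem \cite{Bo}, a holomorphic isomorphism between algebraic models of \eqref{Zk} is algebraic. So the complex scheme $Z_{\delta,U}$ depends only on $\psi$, and we denote it by $Z_{\psi,U}$. Part (1) is Proposition \ref{connected}, and part (2) is \eqref{conj}.
\end{proof}

\section{The Galois action}

\subsection{The conjugation isomorphisms}
Let $N$ be a finite $U$-module. Choose an open normal subgroup $U'$ of $U$ which acts trivially on it. The $U/U'$-torsor $Z_{\delta,U'}\rightarrow Z_{\delta,U}$ defines an \'etale local system $N$ on $Z_{\delta,U}$. By Artin's comparison theorem and the spectral sequence of a semi-simplicial object \cite[\S5]{De}, its \'etale cohomology over $\CC$ is the singular cohomology of $|Z_{\psi,U}(\CC)|$. For $i<n$, Proposition \ref{connected} and \eqref{conj} therefore give Hecke equivariant isomorphisms
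\begin{equation}\label{theta}
\theta_\sigma:\rmH^i(T_{\psi,U},N)\xrightarrow{\ \sim\ }\rmH^i(T_{\sigma\psi,U},N),
\end{equation}
which are transitive in $\sigma$. The isomorphism \eqref{conj} preserves the \'etale Chern class of $\calL$, which has coefficients in roots of unity. Hence
\begin{equation}\label{zeta}
\theta_\sigma(\zeta x)=\chi(\sigma)^{-1}\zeta\,\theta_\sigma(x)\qquad\text{for }x\in\rmH^{i-2}(T_{\psi,U},N).
\end{equation}

The map $\theta_\sigma$ depends on $\delta$ only through $(\Psi,\psi)$. Indeed, any other $(A_0',\lambda_0')$ of type $\Psi$ is isomorphic in the isogeny category to $(A_0,t\lambda_0)$ for a totally positive $t\in F$. Replacing $\lambda$ by $t\lambda$ identifies the two moduli problems, compatibly with \eqref{Zk} and \eqref{conj}. We write $\theta_\sigma^{\Psi,\psi}$ when the dependence matters.

\begin{lemma}\label{antipodal}
For every $\sigma\in\Aut(\CC)$ we have $\theta^{\Psi,\psi}_{c\sigma c}=\iota^*\circ\theta^{\Psi,\psi}_\sigma\circ\iota^*$.
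\end{lemma}

\begin{proof}
Complex conjugation identifies $A(\CC)$ with $(cA)(\CC)$ as real Lie groups with $K$-action, and reverses the complex structure. The same holds for $A_0$. So it does not change $W_0$, the real plane $\ell$, or $\overline{\eta}$. Thus \eqref{conj} for $\sigma=c$ induces the identity of the real manifold \eqref{Zk}, and $\theta_c$ is the identity. By transitivity,
\begin{equation}\label{cc}
\theta^{\Psi,\psi}_{c\sigma c}=\theta^{\overline{\Psi},\overline{\psi}}_\sigma.
\end{equation}

Let $A^*$ denote $A$ with its $K$-action composed with the conjugation of $K$. Put $\delta^*=(A_0^*,\lambda_0,\overline{\psi})$, which has type $\overline{\Psi}$. For a hermitian space $(L,h)$ over $K$, let $L^*$ be $L$ with the conjugate $K$-action and the form $\beta\overline{h}$. The map $x\otimes b\mapsto x\otimes jb$ is an isometry from $L^*\otimes_KB$ to $L\otimes_KB$. Moreover $\WW(A^*)=\WW(A)^*$ if $A^*$ is given the polarization $\beta\lambda$. Transporting $\overline{\eta}$ by these isometries, the rule
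\begin{equation*}
(A,\lambda;L_1,\dots,L_k;V')\longmapsto(A^*,\beta\lambda;L_1^*,\dots,L_k^*;V')
\end{equation*}
defines an algebraic isomorphism $Z_{\delta,U}\cong Z_{\delta^*,U}$ which commutes with \eqref{conj}. On \eqref{Zk} it sends $W_r$ to $W_rj$ and $\ell$ to $\ell j$, so it lies over $\iota$. Therefore $\theta^{\overline{\Psi},\overline{\psi}}_\sigma=\iota^*\circ\theta^{\Psi,\psi}_\sigma\circ\iota^*$, and we conclude by \eqref{cc}.
\end{proof}

\subsection{Proof of Theorem \ref{Galois}}
The group $\Aut(\CC/E)$ fixes $(\Psi,\psi)$. So it acts on $\rmH^i(T_{\psi,U},N)$ through the maps $\theta_\sigma$. Property (1) holds by construction, since the restriction in question is the pull-back to the term of degree zero of $Z_{\delta,U}$. Property (2) is \eqref{zeta}.

Next we check continuity. Over the number field $E_0$ of Proposition \ref{moduli}, the scheme $Z_{\delta,U}$ is an increasing union of open and closed semi-simplicial subschemes of finite type. Their cohomology groups are finite, so the cohomology of $Z_{\delta,U}$ is their inverse limit. In degree $i<n$ this limit is finite, and thus it injects into one of its terms. On that term $\Aut(\CC/E_0)$ acts through the Galois group of a finite extension of $E_0$. Hence our action comes from a continuous action of $\Gal(\overline{\QQ}/E)$.

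By \eqref{zeta}, every $\theta_\sigma$ passes to primitive cohomology. There $\iota^*$ is the identity, because $\iota$ covers the identity of $M_{\tau,U}$. Lemma \ref{antipodal} now shows that the commutator $\sigma^{-1}c\sigma c$ acts trivially on $\rmP^i(M_{\tau,U},N)$ for every $\sigma\in\Aut(\CC)$. These commutators generate a normal subgroup of $\Gal(\overline{\QQ}/\QQ)$. Its fixed field is the largest Galois extension of $\QQ$ on which $c$ is central, which is $\QQ^{\mathrm{cm}}$. This proves (3). \qed

\section{The torsion Jacquet--Langlands correspondence}

\subsection{Proof of Theorem \ref{JL}}
Choose $\psi$ above $\tau$ and $\sigma\in\Aut(\CC)$ with $\sigma\tau=\tau'$. Write $\rmH^i(M)$ for $\rmH^i(M_{\tau,U},N)$ and $\rmH^i(M')$ for $\rmH^i(M_{\tau',U},N)$, and put $\chi=\chi(\sigma)$. We have to descend \eqref{theta} from the twistor spaces, and we do not know that it respects the decomposition \eqref{LH}. For $i<n$ and $x\in\rmH^i(M)$, write
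\begin{equation*}
\theta_\sigma(x)=\alpha(x)+\zeta\,\gamma(x),\qquad\alpha(x)\in\rmH^i(M'),\quad\gamma(x)\in\rmH^{i-2}(M').
\end{equation*}
The map $\alpha$ is Hecke equivariant, and we show that it is bijective. Applying \eqref{zeta} twice gives
\begin{equation}\label{kappa}
\alpha(\kappa x)=\chi^{-2}\kappa\,\alpha(x)\qquad\text{for }x\in\rmH^{i-4}(M).
\end{equation}

We prove surjectivity by induction on $i$. Let $x'\in\rmH^i(M')$. As $\theta_\sigma$ is bijective, we can write $x'=\theta_\sigma(x+\zeta y)$ with $x\in\rmH^i(M)$ and $y\in\rmH^{i-2}(M)$. By \eqref{zeta},
\begin{equation*}
x'=\bigl(\alpha(x)+\chi^{-1}\kappa\,\gamma(y)\bigr)+\zeta\bigl(\gamma(x)+\chi^{-1}\alpha(y)\bigr).
\end{equation*}
Comparing the components in \eqref{LH}, we get $x'=\alpha(x)+\chi^{-1}\kappa\,\gamma(y)$. The class $\gamma(y)$ has degree $i-4$, so it lies in the image of $\alpha$ by induction. By \eqref{kappa} the same is then true of $x'$.

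The same argument for $\sigma^{-1}$ gives a surjection from $\rmH^i(M')$ onto $\rmH^i(M)$. Both groups are finite, so $\alpha$ is bijective. This proves the theorem for $i<n$.

Finally let $i>3n$. We may assume that $\tau\neq\tau'$, so that $F\neq\QQ$. Both manifolds are then closed and oriented, of dimension $4n$. Poincar\'e duality identifies $\rmH^i(M_{\tau,U},N)$ with the Pontryagin dual of $\rmH^{4n-i}(M_{\tau,U},N^\vee)$, and exchanges restriction with transfer. The inverse of the dual of $\alpha$ is the required isomorphism. \qed

\subsection{Proof of the corollary}
Let $i<n$. Apply Theorem \ref{JL} to the trivial modules $N=\frac1m\ZZ/\ZZ$ and pass to the direct limit over $m$. We obtain a Hecke equivariant isomorphism
\begin{equation*}
\Hom(\rmH_i(M_{\tau,U},\ZZ),\QQ/\ZZ)\cong\Hom(\rmH_i(M_{\tau',U},\ZZ),\QQ/\ZZ).
\end{equation*}
The homology groups are finitely generated, so taking Pontryagin duals gives the first assertion. A finitely generated abelian group is determined by its profinite completion and embeds in it. The remaining assertions follow. \qed

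\end{document}
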